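# Boundary estimates for stable solutions of −Δu = f(u) with arbitrary nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cabré, Figalli, Ros-Oton and Serra proved a Hölder estimate up to the boundary for stable solutions of the Dirichlet problem in dimensions $n\le9$, assuming that $f$ is nonnegative, nondecreasing and convex. We prove a global Hölder estimate in terms of the Dirichlet energy with none of these assumptions, and with a constant independent of $f$. We also remove convexity from their estimate in terms of the $L^1$ norm. Consequently, for $n\le 9$, the extremal solution is bounded for every positive superlinear $f$ in every bounded $C^{1,1}$ domain.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded domain and let $f\in C^1(\mathbb R)$. We consider solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ of
$$-\Delta u=f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
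A solution is *stable* if $\int f'(u)\xi^2\le\int|D\xi|^2$ for all $\xi\in C_c^\infty(\Omega)$.

### Previous results

Solving a problem of Brezis, Cabré, Figalli, Ros-Oton and Serra [CFRS, Theorem 1.5] proved that
$$\|u\|_{C^\alpha(\overline\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}\qquad(n\le9) \tag{1.2}$$
when $\Omega$ is $C^3$ and $f$ is **nonnegative, nondecreasing and convex**. They also bounded $\|Du\|_{L^{2+\gamma}}$ in all dimensions, for some $\gamma>0$; that part does not use convexity. Cabré [C3] gave a quantitative proof, and Erneta [E] treated $C^{1,1}$ domains and variable coefficients. In convex domains, moving planes give an $L^\infty$ bound for $n\le9$ under $f\ge0$ alone [CFRS, Corollary 1.4].

*Interior* estimates for arbitrary $f$ are due to Cabré [C1] for $n\le4$, to Peng, Zhang and Zhou [PZZ1] for $n\le5$, and to Huang, Zhou and Zou [HZZ] for $n\le9$. For sharp interior estimates when $n\ge10$, see [PZZ2, HZZ].

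The boundary problem has been posed several times:

- Cabré [C4, §3.5.5] asks whether the three hypotheses on $f$ can be relaxed. See also [C2, Open Problem 2].
- Peng, Zhang and Zhou [PZZ1, Remark 1.4(iii)] ask for a global Hölder estimate without $f\ge0$, even for $n\le5$.
- Cabré, Sanchón and Spruck [CSS] ask for an $L^\infty$ bound in general domains, for $n\le9$, when $f$ is positive, nondecreasing and superlinear, but not necessarily convex.

The paper [HZZ] announces forthcoming work on boundary regularity, which I have not seen.

### New results

The following results answer these three questions for the Laplacian.

**Theorem 1.** *Let $f\in C^1(\mathbb R)$ be arbitrary and let $u$ be a stable solution of (1.1). Assume either that $\Omega$ is $C^{2,1}$, or that $\Omega$ is $C^{1,1}$ and $u\ge0$. If $n\le9$, then*
$$\|u\|_{C^\alpha(\overline\Omega)}\le C\|Du\|_{L^2(\Omega)}. \tag{1.3}$$
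*If $n\ge10$, then for all $y\in\overline\Omega$ and $r>0$,*
$$\int_{\Omega\cap B_r(y)}|Du|^2\le Cr^{2+2\sqrt{n-1}}\int_\Omega|Du|^2. \tag{1.4}$$
*Here $\alpha>0$ depends only on $n$, and $C$ only on $\Omega$.*

Put $p=2n/(n-2)$ if $n\ge3$. If $n=2$, fix any $p\in(2,\infty)$.

**Theorem 2.** *Let $\Omega$ be $C^{1,1}$ and let $u\ge0$ be a stable solution of (1.1).*

*(i) Suppose that on $[0,\infty)$ we have $f\ge-K$ with $K\ge0$, and that $f$ has a primitive $F\ge0$ there. Let $m$ be a median of $u$, so that $m\le2\|u\|_{L^1}/|\Omega|$. Then*
$$\|Du\|_{L^p(\Omega)}\le C\Big(\|u\|_{L^1(\Omega)}+K+\max_{[0,m]}\sqrt F\Big).$$

*(ii) If $f$ is nonnegative and nondecreasing, then $\|Du\|_{L^p(\Omega)}\le C\|u\|_{L^1(\Omega)}$.*

*Here $C=C(\Omega,p)$. If $n\le9$, the same bounds hold for $\|u\|_{C^\alpha(\overline\Omega)}$. In particular, (1.2) holds without convexity.*

**Corollary 3.** *Let $\Omega$ be $C^{1,1}$, and let $f\in C^1([0,\infty))$ satisfy $f(t)/t\to\infty$ as $t\to\infty$. As $\lambda$ ranges over a compact subset of $(0,\infty)$, the nonnegative stable solutions of (1.1) with nonlinearity $\lambda f$ are uniformly bounded in $W^{1,p}_0(\Omega)$. For $n\le9$ they are uniformly bounded in $C^\alpha(\overline\Omega)$.*

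*If also $f>0$, the extremal solution lies in $W^{1,p}_0(\Omega)$, and for $n\le9$ it is bounded and classical.*

Section 7 shows that the dimension 9 and the exponent in (1.4) are optimal, and that monotonicity cannot be dropped from (1.2).

### Method

We start from the fundamental inequality of Dong, Peng, Zhang and Zhou [DPZZ], introduced for the $p$-Laplacian:
$$\Big||D^2uDu|^2-\Delta u\,\Delta_\infty u-\tfrac12\big(|D^2u|^2-(\Delta u)^2\big)|Du|^2\Big|\le\tfrac{n-2}2\big(|D^2u|^2|Du|^2-|D^2uDu|^2\big), \tag{1.5}$$
where $\Delta_\infty u=D^2uDu\cdot Du$. They use it together with the vector field $D^2uDu-\Delta u\,Du$. For solutions of (1.1), this field is the gradient of the classical P-function $\frac12|Du|^2+F(u)$, and stability controls the right side of (1.5). This gives compactness with no information on $f$.

From it we derive a harmonic approximation inequality, Proposition 3.1. The inequality involves no centre of dilation, doubling condition or boundary condition, so it can be summed over a Whitney covering. This is how we reach the boundary. A second new ingredient is a Sternberg–Zumbrun inequality up to the boundary for arbitrary $f$, Lemma 2.2.

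The test functions $x\cdot Du$ and $|Du|-N\cdot Du$ come from [CFRS]. Several ingredients also appear in the interior proof of [HZZ], which has priority for them: the bound in Lemma 2.1, the Riesz representation of the reaction terms, the use of a weak $(1,1)$ estimate and of the field $|Du|Du$, and averaging over scales. We do not rely on any theorem of these papers. Only standard real analysis and linear elliptic theory are assumed.

## 2. Consequences of stability

Repeated indices are summed, and $u_i=\partial_iu$. Write
$$Q(\xi,\psi)=\int_\Omega D\xi\cdot D\psi-f'(u)\xi\psi,\qquad Q(\xi)=Q(\xi,\xi).$$
In a $C^{1,1}$ domain, a solution of (1.1) lies in $W^{2,s}(\Omega)$ for all $s<\infty$, and hence in $C^1(\overline\Omega)$. The form $Q$ is continuous on $H^1(\Omega)$ and, by stability, nonnegative on $H^1_0(\Omega)$. Differentiating the equation gives
$$Q(u_i,\psi)=0\qquad(\psi\in H^1_0(\Omega)). \tag{2.1}$$
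For $\xi,\psi\in H^1$ and Lipschitz $g$, the product rule gives
$$\begin{aligned}Q(g\xi,\psi)-Q(\xi,g\psi)&=\int Dg\cdot(\xi D\psi-\psi D\xi),\\ Q(g\xi)&=Q(\xi,g^2\xi)+\int\xi^2|Dg|^2.\end{aligned} \tag{2.2}$$

Set
$$w=|Du|,\qquad A=(|D^2u|^2-|Dw|^2)^{1/2},\qquad \mathcal V=\{u_1,\dots,u_n,w\}.$$
Almost everywhere on $\{w=0\}$, the quantities $D^2u$, $Dw$ and $A$ vanish. On $\{w>0\}$ let $\nu=Du/w$. There we have $A=w|D\nu|$ and
$$wDu_i-u_iDw=w^2D\nu^i,\qquad u_jDu_i-u_iDu_j=w^2(\nu^jD\nu^i-\nu^iD\nu^j).$$
Therefore, for $v\in\mathcal V$ and Lipschitz $g$,
$$|u_iD(gv)-gv\,Du_i|\le w^2|Dg|+|g|wA. \tag{2.3}$$

For $\phi\in C_c^\infty(\Omega)$, (2.1) and (2.2) give $Q(u_i\phi)=\int u_i^2|D\phi|^2$ for each $i$. Also $Q(w\phi)=\sum_iQ(u_i\phi)-\int A^2\phi^2$. Hence
$$\int A^2\phi^2\le\int w^2|D\phi|^2,\qquad Q(v\phi)\le\int w^2|D\phi|^2\quad(v\in\mathcal V). \tag{2.4}$$
The first inequality is due to Sternberg and Zumbrun [SZ]. Neither (2.4) nor the next lemma uses the boundary condition.

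**Lemma 2.1.** *If $F'=f$, then $P=\frac12w^2+F(u)$ satisfies $|DP|\le\sqrt{n-1}\,wA$.*

*Proof.* We have $DP=D^2uDu-\Delta u\,Du$. On expanding the square, we see that the expression inside the absolute value in (1.5) equals $\frac12(|DP|^2-w^2A^2)$. The right side of (1.5) equals $\frac{n-2}2w^2A^2$, and the claim follows.

One can also check it directly. In coordinates with $\nu=e_n$ at the given point,
$$DP=w\Big(u_{1n},\dots,u_{n-1,n},-\sum_{i<n}u_{ii}\Big),\qquad A^2=\sum_{i<n}\sum_{j\le n}u_{ij}^2.\qquad∎$$

**Lemma 2.2.** *Let $\Omega$ be $C^{1,1}$ and let $u\ge0$ be a stable solution of (1.1). Let $\eta$ and the vector field $N$ be Lipschitz on $\overline\Omega$. Assume that $|N|\le1$, and that $N$ is the inner unit normal on $\partial\Omega\cap\{\eta\ne0\}$. Then*
$$\int_\Omega A^2\eta^2\le C(n)\int_\Omega w^2\big(|D\eta|^2+\eta^2|DN|^2\big).$$

*Proof.* Let $z=w-N^iu_i$. Since $u\ge0$, we have $Du=wN$ on $\partial\Omega\cap\{\eta\ne0\}$. Thus $z\eta$ and $(u_i-N^iw)\eta^2$ lie in $H^1_0(\Omega)$. By stability and (2.2),
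$$0\le\int z^2|D\eta|^2+Q(w,z\eta^2)-Q(N^iu_i,z\eta^2).$$
Using $wDw=u_iDu_i$, and then (2.1),
$$Q(w,w\eta^2)+\int A^2\eta^2=Q(u_i,u_i\eta^2)=Q(u_i,N^i\eta^2w).$$
Subtract $Q(w,N^i\eta^2u_i)$ and apply (2.2):
$$Q(w,z\eta^2)+\int A^2\eta^2=\int D(N^i\eta^2)\cdot(wDu_i-u_iDw).$$
Again by (2.1) and (2.2),
$$Q(N^iu_i,z\eta^2)=\int DN^i\cdot\big(u_iD(z\eta^2)-z\eta^2Du_i\big).$$
Put $\Lambda=|D\eta|+|\eta||DN|$. Estimating the last two right sides by (2.3), we obtain
$$\int A^2\eta^2\le C\int\big(w^2\Lambda^2+w\Lambda A|\eta|\big).$$
The left side is finite, so Young's inequality finishes the proof. ∎

## 3. Harmonic approximation

A *defect field* for $u$ in an open set $U$ is a family $Z=(Z_v)_{v\in\mathcal V}$ of vector fields in $L^2(U)$ such that
$$v\,\Delta u=\operatorname{div}(wZ_v)\quad\text{in }\mathcal D'(U),\qquad v\in\mathcal V. \tag{3.1}$$
We norm $H^{-1}(U)$ by duality with $\|D\psi\|_{L^2(U)}$.

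**Proposition 3.1.** *Let $U$ be a bounded open set on which Hardy's inequality holds:*
$$\int_U\frac{\psi^2}{\operatorname{dist}(x,\partial U)^2}\le C_H\int_U|D\psi|^2\qquad(\psi\in C_c^\infty(U)).$$
*Let $u\in C^2(U)\cap H^1(U)$ be a stable solution of $-\Delta u=f(u)$ in $U$, with a defect field $Z$. Then for every $\delta>0$,*
$$\|\Delta u\|_{H^{-1}(U)}\le\delta\|Du\|_{L^2(U)}+C(n,C_H,\delta)\|Z\|_{L^2(U)}.$$

We need two lemmas. The first is in the spirit of Allard's strong constancy lemma [A]. In both, $B$ is a ball.

**Lemma 3.2.** *Let $g_k$ be bounded in $L^1(B)$ and converge in distributions to $g\in L^1(B)$. Suppose that for every $t>0$ one can write*
$$\Delta g_k=\partial_{ij}a_k^{ij}+\partial_ib_k^i,$$
*with $a_k\in L^2_{\rm loc}$, $\limsup_k\|a_k\|_{L^1}\le t$ and $\sup_k\|b_k\|_{L^1}<\infty$. Then $g_k\to g$ in measure.*

*Proof.* Fix $t>0$ and $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$. Put $h_k=\chi g_k$ and $h=\chi g$. The product rule gives
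$$\Delta h_k=\partial_{ij}(\chi a_k^{ij})+\partial_i\tilde b_k^i+\tilde b_k^0,$$
where the $\tilde b_k$ are supported in $\operatorname{supp}\chi$ and are bounded in $L^1$ for large $k$. Convolving with the fundamental solution $\Gamma$ gives
$$h_k=T(\chi a_k)+Y_k,\qquad Y_k=\partial_i\Gamma*\tilde b_k^i+\Gamma*\tilde b_k^0,$$
where $Ta=\partial_{ij}(\Gamma*a^{ij})$ is of weak type $(1,1)$. For a standard mollifier $\varrho_\tau$,
$$h_k-h=T\big(\chi a_k-\varrho_\tau*(\chi a_k)\big)+(Y_k-\varrho_\tau*Y_k)+(\varrho_\tau*h-h)+\varrho_\tau*(h_k-h).$$
The second and third terms tend to zero in $L^1(B)$ as $\tau\to0$, uniformly in $k$, because $\Gamma,D\Gamma,h\in L^1_{\rm loc}$. For fixed $\tau$, the fourth tends to zero in $L^1(B)$ as $k\to\infty$. Hence
$$\limsup_k|\{|h_k-h|>s\}|\le Ct/s\qquad\text{for every }s>0.$$
Since $t$ and $\chi$ are arbitrary, the lemma follows. ∎

Given $0\le W\in H^1(B)$, extend it to a nonnegative function in $H^1(\mathbb R^n)$. Let $W_\tau$ be its convolution with the probability density proportional to $e^{-|x|/\tau}$, and put $d_\tau=|W-W_\tau|$. Then $W_\tau\in C^1$, and
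$$|DW_\tau|\le W_\tau/\tau,\qquad W_\tau\to W\text{ in }H^1,\qquad\|d_\tau\|_{L^2}=O(\tau)\quad\text{as }\tau\to0. \tag{3.2}$$

**Lemma 3.3.** *Let $V\in L^2(B;\mathbb R^n)$, with $W=|V|\in H^1(B)$. If $\int V\cdot D(W\phi)=0$ for all $\phi\in C^1_c(B)$, then $\operatorname{div}V=0$.*

*Proof.* Fix $\psi\in C_c^\infty(B)$ and $t>0$. Take $\phi=\psi/\mu$ with $\mu=W_\tau+t$. This gives
$$0=\int\frac W\mu V\cdot D\psi+\int\frac\psi\mu V\cdot(DW-DW_\tau)+\int\psi\,\frac{\mu-W}{\mu^2}\,V\cdot DW_\tau.$$
The second integral tends to zero as $\tau\to0$. We have $W\le\mu+d_\tau$ and $|\mu-W|\le t+d_\tau$. By (3.2), the third integrand is therefore bounded in absolute value by
$$|\psi|\Big[\Big(\frac t\mu+\frac{2d_\tau}t\Big)|DW_\tau|+\frac{d_\tau^2}{t\tau}\Big].$$
Letting $\tau\to0$ and using (3.2) again,
$$\Big|\int\frac W{W+t}V\cdot D\psi\Big|\le\int|\psi|\frac t{W+t}|DW|.$$
Now let $t\to0$. Both $V$ and $DW$ vanish a.e. on $\{W=0\}$, so $\int V\cdot D\psi=0$. ∎

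*Proof of Proposition 3.1.* We first prove the local estimate
$$\|\Delta u\|_{H^{-1}(B_r)}\le\delta\|w\|_{L^2(B_{4r})}+C(n,\delta)\|Z\|_{L^2(B_{4r})} \tag{3.3}$$
for stable solutions in $B_{4r}$. Dilations and multiplication by positive constants preserve the class of stable solutions, with a change of $f$. Under both operations $Z$ scales like $Du$.

So if (3.3) fails for some $\delta$, there are stable solutions $u^k$ in $B_4$, with nonlinearities $f_k$ and defect fields $Z^k$, such that
$$\|w_k\|_{L^2(B_4)}=1,\qquad\|Z^k\|_{L^2(B_4)}\to0,\qquad\|\Delta u^k\|_{H^{-1}(B_1)}\ge\delta.$$
Here we used the trivial bound $\|\Delta u\|_{H^{-1}}\le\|w\|_{L^2}$. Note that $w_kZ^k\to0$ in $L^1(B_4)$. We pass to subsequences freely, and assume $V_k:=Du^k\rightharpoonup V$ in $L^2$.

**Step 1: $w_k$ converges strongly.** Fix $\chi_0\in C_c^\infty(B_1)$ with integral one. Choose the primitive $F_k$ so that $g_k=F_k(u^k)$ satisfies $\int g_k\chi_0=0$. By Lemma 2.1 and (2.4), the function $P_k=\frac12w_k^2+g_k$ satisfies
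$$DP_k=w_kG_k,\qquad\|G_k\|_{L^2(B_3)}\le C,$$
where we take $G_k=0$ on $\{w_k=0\}$. Since $\int P_k\chi_0$ is bounded, $P_k$ is bounded in $W^{1,1}(B_3)$. We may assume that $P_k\to P$ in $L^1(B_3)$ and $G_k\rightharpoonup G$ in $L^2(B_3)$. In particular, $g_k$ is bounded in $L^1(B_3)$.

By (3.1), $\partial_ig_k=-\partial_iu^k\,\Delta u^k$ is the divergence of a field in $L^2_{\rm loc}$ that tends to zero in $L^1$. Together with the normalization, this gives $g_k\to0$ in distributions. Lemma 3.2 then gives $g_k\to0$ in measure on $B_3$.

Since $g_k^+\le|P_k|$, the positive parts are uniformly integrable. Hence $g_k^+\to0$ in $L^1(B_3)$. For $0\le\chi\in C_c^\infty(B_3)$, it follows that
$$\int\chi|g_k|=2\int\chi g_k^+-\int\chi g_k\to0.$$
Thus $w_k^2\to2P$ in $L^1(B_2)$, and so $w_k\to W:=\sqrt{2P}$ in $L^2(B_2)$.

In the limit, $DP=WG$. Applying the chain rule to $\sqrt{2P+t}$ and letting $t\downarrow0$, we find that $W\in H^1(B_2)$ and $DW=G\,1_{\{W>0\}}$.

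**Step 2: $V_k$ converges strongly.** From $DP_k=w_kDw_k-\Delta u^k\,V_k$ we get
$$\operatorname{div}(w_kV_k)=2w_k\Delta u^k+V_k\cdot G_k.$$
By (3.1), the field $S_k=w_kV_k-2w_kZ^k_w$ therefore satisfies
$$\operatorname{div}S_k=V_k\cdot G_k. \tag{3.4}$$
For fixed $\mu=W_\tau+t$, write
$$\Delta u^k=\operatorname{div}(V_k-S_k/\mu)+\operatorname{div}(S_k/\mu). \tag{3.5}$$
The last term is bounded in $L^1(B_2)$, by (3.4). By Step 1,
$$\limsup_k\|V_k-S_k/\mu\|_{L^1(B_2)}\le\int_{B_2}\frac{W|\mu-W|}\mu\le\int_{B_2}\Big(t+d_\tau+\frac{Wd_\tau}t\Big).$$
This is as small as we wish if we choose first $t$ and then $\tau$ small.

After differentiating (3.5), we can therefore apply Lemma 3.2 to each component of $V_k$. So $V_k\to V$ in measure. Since $|V_k|\to W$ in $L^2(B_2)$, we conclude that $V_k\to V$ in $L^2(B_2)$ and $|V|=W$.

**Step 3: the limit is harmonic.** Passing to the limit in (3.4) gives $\operatorname{div}(WV)=V\cdot DW$. By Lemma 3.3, $\operatorname{div}V=0$. Hence
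$$\|\Delta u^k\|_{H^{-1}(B_1)}\le\|V_k-V\|_{L^2(B_1)}\to0.$$
This contradiction proves (3.3).

**Step 4: summation.** Take a Whitney covering of $U$ by balls $B^j$ of radius $r_j\simeq\operatorname{dist}(B^j,\partial U)$, such that the balls $4B^j$ lie in $U$ and have bounded overlap. Take a subordinate partition of unity $\chi_j$ with $|D\chi_j|\le C/r_j$. For $\psi\in C_c^\infty(U)$, Hardy's inequality gives
$$\sum_j\|D(\chi_j\psi)\|_{L^2}^2\le C(n,C_H)\|D\psi\|_{L^2}^2.$$
Apply (3.3) in each $B^j$, test with $\chi_j\psi$, and sum using Cauchy–Schwarz:
$$\Big|\int_UDu\cdot D\psi\Big|\le C(n,C_H)\big(\delta\|w\|_{L^2(U)}+C(n,\delta)\|Z\|_{L^2(U)}\big)\|D\psi\|_{L^2}.$$
Renaming $\delta$ completes the proof. ∎

## 4. Dilations near the boundary

Let $u$ be a stable solution of (1.1) in a bounded $C^{1,1}$ domain, and write $\Omega_\rho=\Omega\cap B_\rho$. For $0<\kappa\le1$, call the pair $(\Omega,u)$ *$\kappa$-flat* in either of the following cases.

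- **Interior case:** $B_1\subset\Omega$.
- **Boundary case:** $\Omega_1=B_1\cap\{x_n>\gamma(x')\}$, where $\gamma(0)=0$, $D\gamma(0)=0$ and $|D^2\gamma|\le\kappa$ on $\{|x'|<1\}$. In addition, either $u\ge0$, or $\gamma\in C^{2,1}$ with $|D^3\gamma|\le\kappa$.

This property is preserved on passing to $(\Omega/\rho,u(\rho\,\cdot))$ with $\rho\le1$. In this section and in Lemma 5.1, constants depend only on $n$ unless indicated otherwise.

Put $q=0$ in the interior case, and $q=x'\cdot D\gamma-\gamma$ in the boundary case. Define
$$X=x+qe_n,\qquad c=X\cdot Du.$$
In $B_1$ we have $|q|\le\kappa|x|^2$, $|Dq|\le\kappa|x|$ and $\operatorname{div}X=n$. If $|D^3\gamma|\le\kappa$, then also $|D^2q|\le2\kappa$. The field $X$ is tangent to $\partial\Omega\cap B_1$, so $c$ vanishes there.

For $\xi\in H^1_0(\Omega)$ supported in $B_1$, (2.1) and (2.2) give
$$Q(c,\xi)=-2\int\xi\Delta u+\int Dq\cdot(u_nD\xi-\xi Du_n). \tag{4.1}$$

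**Lemma 4.1.** *Let $(\Omega,u)$ be $\kappa$-flat, and let $\eta$ be Lipschitz with compact support in $B_1$. Set*
$$J(\eta)=\int_\Omega\Big[(x\cdot Du)^2|D\eta|^2+\big(2(x\cdot Du)Du-w^2x\big)\cdot D(\eta^2)-(n-2)w^2\eta^2\Big].$$
*Then*
$$0\le Q(c\eta)\le J(\eta)+C\kappa\int_\Omega w^2|x|\big(\eta^2+|x|^2|D\eta|^2\big). \tag{4.2}$$
*If $\eta=1$ on $B_s$, then $u$ has a defect field in $\Omega_s$ with*
$$\|Z\|_{L^2(\Omega_s)}\le C\big(Q(c\eta)^{1/2}+\kappa\|w\|_{L^2(\Omega_s)}\big). \tag{4.3}$$

*Proof.* Since $c\eta\in H^1_0(\Omega)$, we have
$$0\le Q(c\eta)=\int c^2|D\eta|^2+Q(c,c\eta^2).$$
Use (4.1) with $\xi=c\eta^2$, together with the Rellich identity
$$-2c\Delta u=-\operatorname{div}(2cDu-w^2X)-(n-2)w^2+2u_nDq\cdot Du.$$
The field $2cDu-w^2X$ is tangent to $\partial\Omega\cap B_1$, so no boundary term appears. We obtain
$$\begin{aligned}Q(c\eta)={}&\int\Big[c^2|D\eta|^2+(2cDu-w^2X)\cdot D(\eta^2)-(n-2)w^2\eta^2\Big]\\&+\int\Big[2\eta^2u_nDq\cdot Du+u_nu_jDq\cdot D(X^j\eta^2)\Big]+I,\end{aligned}$$
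where
$$I=\int\eta^2X^jq_k\,(u_nu_{jk}-u_ju_{nk}).$$
By the bounds on $q$ and $Dq$, the sum of the first two integrals differs from $J(\eta)$ by at most the error term in (4.2). It remains to bound $I$ in the boundary case.

If $u\ge0$, then (2.3) gives
$$|I|\le C\kappa\int|x|^2\eta^2wA\le C\kappa\int\big(|x|w^2\eta^2+|x|^3A^2\eta^2\big).$$
Apply Lemma 2.2 with the cutoff $|x|^{3/2}\eta$ and with $N=(-D\gamma,1)/\sqrt{1+|D\gamma|^2}$ in $B_1$. This bounds $|I|$ by the error term in (4.2).

If instead $|D^3\gamma|\le\kappa$, integrate by parts using
$$u_nu_{jk}-u_ju_{nk}=\partial_j(u_nu_k)-\partial_n(u_ju_k).$$
The boundary term contains the factor $N^ju_n-N^nu_j$. This vanishes because $Du$ is parallel to the normal $N$. Since
$$|D(\eta^2X^jq_k)|\le C\kappa\big(|x|\eta^2+|x|^2|\eta||D\eta|\big),$$
we again obtain (4.2).

To prove (4.3), take $\xi=v\phi$ in (4.1), with $v\in\mathcal V$ and $\phi\in C_c^\infty(\Omega_s)$. Then $Q(c,\xi)=Q(c\eta,\xi)$. Cauchy–Schwarz for the nonnegative form $Q$, with (2.3) and (2.4), gives
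$$2\Big|\int\phi\,v\Delta u\Big|\le\big(Q(c\eta)^{1/2}+2\kappa\|w\|_{L^2(\Omega_s)}\big)\|wD\phi\|_{L^2}.$$
Thus $wD\phi\mapsto-\int\phi\,v\Delta u$ is a well-defined bounded linear functional on a subspace of $L^2(\Omega_s;\mathbb R^n)$. The Riesz representation theorem provides $Z_v$. ∎

Let $a=n-2$ if $n\le10$, and $a=2+2\sqrt{n-1}$ if $n\ge10$. The two definitions agree at $n=10$, and always $a\le n-2$. Fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$.

**Lemma 4.2.** *There is $\kappa_1(n)>0$ with the following property. If $(\Omega,u)$ is $\kappa_1$-flat and $\int_{\Omega_1}w^2\le1$, then*
$$\int_{\Omega_\rho}w^2\le C\rho^a\qquad(0<\rho\le1).$$
*If $n\le9$, then also $\int_{\Omega_1}|x|^{-n}(x\cdot Du)^2\le C$.*

*Proof.* Both claims are trivial for $n=2$, so let $n\ge3$. The number $M=\sup_{\rho\le1}\rho^{-a}\int_{\Omega_\rho}w^2$ is finite because $w$ is bounded.

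For $\rho\le\frac12$, use (4.2) with $\eta=\max(|x|,\rho)^{-a/2}\zeta$. By summing over dyadic annuli, the error term is at most
$$C\kappa_1\int_{\Omega_1}w^2|x|^{1-a}\le C\kappa_1M.$$
Writing $u_r=x\cdot Du/|x|$ and computing $J(\eta)$, we obtain
$$(n-2)\rho^{-a}\int_{\Omega_\rho}w^2+\int_{\Omega_{1/2}\setminus B_\rho}|x|^{-a}\Big[(n-2-a)w^2+\Big(2a-\frac{a^2}4\Big)u_r^2\Big]\le C+C\kappa_1M.$$
For $n\le10$, the bracket equals $\frac14(n-2)(10-n)u_r^2$. For $n\ge10$, it is at least $(n-2+a-a^2/4)u_r^2=0$.

Hence $M\le C+C\kappa_1M$, which gives $M\le C$ for small $\kappa_1$. Letting $\rho\to0$ gives the second claim. ∎

## 5. Proof of Theorem 1

Put $E(\rho)=\rho^{2-n}\int_{\Omega_\rho}w^2$.

**Lemma 5.1.** *Let $n\le9$. There are $\kappa_0,\theta\in(0,\frac12)$, depending only on $n$, such that every $\kappa_0$-flat pair satisfies $E(r)\le\frac12E(1)$ for some $r\in[\theta,\frac12]$.*

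*Proof.* We may assume that $E(1)=1$ and $\kappa_0\le\kappa_1$. Set $\zeta_\rho=\zeta(\cdot/\rho)$ and
$$\Theta(\rho)=\rho^{2-n}\int_\Omega w^2\zeta_\rho^2,\qquad R(\rho)=\rho^{-n}\int_{\Omega_\rho}(x\cdot Du)^2.$$
By Lemma 4.2 and Fubini's theorem,
$$0\le\Theta,R\le E\le C\quad\text{on }(0,1],\qquad\int_0^1R(\rho)\frac{d\rho}\rho\le C.$$
Moreover,
$$\rho\Theta'(\rho)=-\rho^{2-n}\int_\Omega w^2\big((n-2)\zeta_\rho^2+x\cdot D(\zeta_\rho^2)\big).$$
Thus (4.2) gives
$$\rho^{2-n}Q(c\zeta_\rho)\le\rho\Theta'(\rho)+C\sqrt{R(\rho)}+C\rho.$$
For $L\ge1$, the integral of the right side over $[e^{-L},1]$ with respect to $d\rho/\rho$ is at most $C\sqrt L$. So there is $\rho\in[e^{-L},1]$ with
$$\rho^{2-n}Q(c\zeta_\rho)\le CL^{-1/2}.$$

Let $s=\rho/2$. The set $\Omega_s$ is a ball, or the intersection of a ball with the epigraph of a 1-Lipschitz function. Adding the Hardy inequalities of these two sets shows that $\Omega_s$ satisfies Hardy's inequality with an absolute constant.

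Let $h$ be harmonic in $\Omega_s$ with $u-h\in H^1_0(\Omega_s)$. Then $\|D(u-h)\|_{L^2(\Omega_s)}=\|\Delta u\|_{H^{-1}(\Omega_s)}$. By (4.3) and Proposition 3.1,
$$s^{2-n}\int_{\Omega_s}|D(u-h)|^2\le C\delta^2+C_\delta(L^{-1/2}+\kappa_0^2).$$
Since $h$ vanishes on $\partial\Omega\cap B_s$, there is $\beta=\beta(n)>0$ such that, for $0<\sigma<1$,
$$\int_{\Omega_{\sigma s}}|Dh|^2\le C\sigma^{n-2+2\beta}\int_{\Omega_s}|Dh|^2\le C\sigma^{n-2+2\beta}\int_{\Omega_s}w^2.$$
In the boundary case, the first inequality follows by flattening the graph, reflecting oddly, and applying the De Giorgi–Nash and Caccioppoli estimates. Combining the last two displays,
$$E(\sigma s)\le C\sigma^{2\beta}+\sigma^{2-n}\big(C\delta^2+C_\delta(L^{-1/2}+\kappa_0^2)\big).$$
Choose $\sigma$, then $\delta$, then $L$ and $\kappa_0$, so that the right side is at most $\frac12$. Take $r=\sigma s$ and $\theta=\sigma e^{-L}/2$. ∎

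*Proof of Theorem 1.* Suppose first that $n\le9$ and that the pair is $\kappa_0$-flat. Iterating Lemma 5.1 gives radii $r_j$ with
$$r_0=1,\qquad\theta\le r_{j+1}/r_j\le\tfrac12,\qquad E(r_j)\le2^{-j}E(1).$$
Define $\alpha$ by $\theta^{2\alpha}=\frac12$. Then
$$\int_{\Omega_r}w^2\le C(n)\,r^\omega\int_{\Omega_1}w^2\qquad(0<r\le1), \tag{5.1}$$
with $\omega=n-2+2\alpha$. For $n\ge10$, Lemma 4.2 gives (5.1) for $\kappa_1$-flat pairs, with $\omega=2+2\sqrt{n-1}$.

Under either hypothesis of the theorem, the required flatness holds at every boundary point, after a rigid motion and a dilation whose ratio depends only on $\Omega$. Hence, for $y\in\partial\Omega$ and all $r>0$,
$$\int_{\Omega\cap B_r(y)}w^2\le C(\Omega)\,r^\omega\int_\Omega w^2. \tag{5.2}$$

Now let $y\in\Omega$, let $y^*$ be a nearest boundary point, and put $d=|y-y^*|$. If $r\ge d$, then $B_r(y)\subset B_{2r}(y^*)$, so (5.2) holds at $y$. If $r<d$, apply the interior case of (5.1) in $B_d(y)$, and then the estimate for radius $d$. Thus (5.2) holds for all $y\in\overline\Omega$.

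For $n\ge10$, this is (1.4). For $n\le9$, extend $u$ by zero and apply Morrey's Dirichlet growth theorem to obtain (1.3). ∎

## 6. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* (i) Lemma 2.2, with $\eta=1$ and a Lipschitz extension of the normal, gives $\|A\|_{L^2(\Omega)}\le C\|w\|_{L^2(\Omega)}$.

Let $\Phi=\sqrt{2P}=\sqrt{w^2+2F(u)}$, so that $\Phi\ge w$. By Lemma 2.1, $|D\sqrt{2P+t}|\le\sqrt{n-1}\,A$ for every $t>0$. Hence $\Phi\in H^1(\Omega)$ and $\|D\Phi\|_{L^2}\le C\|w\|_{L^2}$.

The set $\{u\le m\}$ has measure at least $|\Omega|/2$. The Sobolev–Poincaré inequality therefore gives
$$\|w\|_{L^p}\le\|\Phi\|_{L^p}\le C\|D\Phi\|_{L^2}+C\|\Phi\|_{L^2(\{u\le m\})}\le C\|w\|_{L^2}+C\max_{[0,m]}\sqrt F. \tag{6.1}$$

Let $\varepsilon>0$. Use Hölder's inequality on a thin boundary strip and interpolation on its complement. This gives $\Omega'\Subset\Omega$, independent of $u$, with
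$$\|w\|_{L^2(\Omega)}\le\varepsilon\|w\|_{L^p(\Omega)}+C_\varepsilon\|w\|_{L^1(\Omega')}.$$
Take $\Omega'\Subset\Omega''\Subset\Omega$. Since $|\Delta u|\le2K-\Delta u$, integration against a cutoff gives $\|\Delta u\|_{L^1(\Omega'')}\le C(\|u\|_{L^1}+K)$. The interior $W^{1,1}$ estimate for the Laplacian then gives
$$\|w\|_{L^1(\Omega')}\le C(\|u\|_{L^1}+K).$$
Insert these bounds in (6.1) and choose $\varepsilon$ small. This proves (i).

(ii) Take $K=0$ and $F(t)=\int_0^tf$. Let $\varphi_1>0$ be the first Dirichlet eigenfunction of $\Omega$, with eigenvalue $\lambda_1$. Then
$$f(m)\int_{\{u\ge m\}}\varphi_1\le\int f(u)\varphi_1=\lambda_1\int u\varphi_1.$$
Since $|\{u\ge m\}|\ge|\Omega|/2$, it follows that $f(m)\le C\|u\|_{L^1}$. Hence $\max_{[0,m]}F\le mf(m)\le C\|u\|_{L^1}^2$, and (i) applies.

The Hölder bounds follow from Theorem 1. ∎

*Proof of Corollary 3.* The identity $\lambda\int f(u)\varphi_1=\lambda_1\int u\varphi_1$ and superlinearity give $\int|f(u)|\varphi_1\le C$. Let $\psi\in H^1_0(\Omega)$ solve $-\Delta\psi=1$. By Hopf's lemma, $\psi\le C\varphi_1$. Therefore
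$$\int u=\lambda\int f(u)\psi\le C.$$
A superlinear $f$ is bounded below on $[0,\infty)$ and has a nonnegative primitive there. So Theorem 2(i) gives the uniform bounds.

If $f>0$, the method of sub- and supersolutions gives minimal positive solutions $u_\lambda$ on a maximal interval $0<\lambda<\lambda^*<\infty$. They increase with $\lambda$, and the extremal solution is by definition $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$.

Each $u_\lambda$ is stable. Otherwise, subtracting a small multiple of the first eigenfunction of the linearized operator would give a smaller positive supersolution, contradicting minimality. The uniform bounds therefore pass to $u^*$. For $n\le9$, linear theory then shows that $u^*$ is classical. ∎

## 7. Sharpness

**The dimension and the exponent.** In the unit ball, $-2\log|x|$ is an extremal solution for $n\ge10$, and $|x|^{2-n/2+\sqrt{n-1}}-1$ is one for $n\ge11$ [BV]. Both are limits of classical stable solutions with bounded energy. Hence (1.3) fails for $n\ge10$, and the exponent in (1.4) cannot be increased.

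**The right-hand side.** Let $f_\varepsilon(t)=\varepsilon^{-2}(1-t)_+^2$, which is nonnegative and convex. Let $u_\varepsilon$ minimize
$$\int_\Omega\tfrac12|Du|^2+\tfrac1{3\varepsilon^2}(1-u)_+^3$$
over $H^1_0(\Omega)$. Then $0\le u_\varepsilon\le1$, and $u_\varepsilon$ solves (1.1) with $f=f_\varepsilon$. It is stable because $f_\varepsilon'\le0$.

Comparison with $\min(\operatorname{dist}(\cdot,\partial\Omega)/\varepsilon,1)$ gives $\int(1-u_\varepsilon)^3\le C\varepsilon$. Thus $u_\varepsilon\to1$ in $L^3$, so the family is unbounded in $H^1_0(\Omega)$ and in every $C^\alpha(\overline\Omega)$.

Consequently, the energy in (1.3) cannot be replaced by $\|u\|_{L^1}$. For the same reason, neither the term involving $F$ in Theorem 2(i) nor the monotonicity in Theorem 2(ii) can be omitted. This example does not decide whether the weaker bound $\|u\|_{L^\infty}\le C(\Omega)\|u\|_{L^1}$ holds for all $f\ge0$ in nonconvex domains, and we leave that question open.
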